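\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{coro}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conj}[equation]{Conjecture}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\afrak}{\mathfrak{a}}
\newcommand{\qfrak}{\mathfrak{q}}
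\newcommand{\pfrak}{\mathfrak{p}}
\newcommand{\lfrak}{\mathfrak{l}}
\newcommand{\Nfrak}{\mathfrak{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\gl}{\mathrm{GL}_2}
\newcommand{\Sl}{\mathrm{SL}_2}
\newcommand{\Iw}{\mathrm{Iw}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Derivatives at the trivial zero of the $p$-adic $L$-function of the symmetric square of a Hilbert modular form of finite slope}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $F$ be a totally real field, $p$ any prime and $g$ the number of primes of $F$ above $p$. We consider a cuspidal Hilbert eigenform of any cohomological weight, level and Nebentypus, with a regular non-critical refinement at $p$ of arbitrary slope. We assume that its adjoint Selmer group vanishes, which is a theorem for forms without complex multiplication. We construct the $p$-adic $L$-function of its symmetric square, show that the trivial zero has order at least $g$, and prove the formula of Greenberg and Benois for the $g$-th derivative. The result applies in particular to elliptic curves with supersingular reduction.

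\tableofcontents

\section{Introduction}

This paper is about trivial zeros of $p$-adic $L$-functions in the absence of any ordinarity assumption. Let $V$ be the $p$-adic realization of a motive over $\Q$ which is critical at $s=0$, with $L(V,0)\neq0$, and let $D$ be a regular submodule of $D_{\mathrm{st}}(V)$. Following Coates and Perrin-Riou \cite{CPR}, one expects a $p$-adic $L$-function $L_p(V,D,s)$ whose value at $0$ is $e(V,D)L(V,0)/\Omega_V$. Here $\Omega_V$ is a period and $e(V,D)$ is a product of Euler type factors at $p$. Greenberg \cite{Gr} in the ordinary case, and Benois \cite{Be} in general, defined a number $\Ll(V,D)$ by Galois cohomology and predicted the following formula.

\begin{conj}\label{MainCo}
Suppose that exactly $g$ factors of $e(V,D)$ vanish, and let $e^*(V,D)$ be the product of the others. Then
\[
L_p(V,D,s)=\Ll(V,D)\,e^*(V,D)\frac{L(V,0)}{\Omega_V}\,s^g+O(s^{g+1}).
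\]
\end{conj}

For the symmetric square of an elliptic modular form one has $g=1$. The Steinberg case was treated by Greenberg and Tilouine (unpublished) and by Rosso \cite{Ro2,Ro3}; see \cite{LR,BGW} for groups of higher rank. Dasgupta \cite{Da} treated ordinary forms by factoring a $p$-adic Rankin $L$-function, and \cite{AL,BH} develop this approach for non-ordinary forms. It rests on Beilinson--Flach elements, which are available only over $\Q$.

Over a totally real field, Rosso \cite{Ro1} proved the conjecture when $p\geq3$ has a single prime above it and the form has parallel weight $2$, trivial Nebentypus, squarefree conductor divisible by the primes above $2$, and is Steinberg at $p$. He deduced it for certain abelian base changes of such forms. Zeros of higher order have also been computed for the standard $L$-function of a Hilbert modular form \cite{Sp1,BDJ} and for Hecke characters \cite{DKV}.

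Let $F$ be a totally real field of degree $d$, let $I$ be its set of embeddings, and let $g$ be the number of its primes above $p$. We fix an isomorphism $\C\cong\C_p$. Let $\pi$ be a cuspidal representation of $\gl(\Aa_F)$ with central character $\omega$ of finite order, holomorphic of weight $k=(k_\sigma)_{\sigma\in I}$, where the $k_\sigma\geq2$ have the same parity. A \emph{refinement} is a character $\mu=(\mu_v)_{v\mid p}$ of $F_p^\times$ such that each $\pi_v$ embeds in the normalized induced representation $\mathrm{Ind}(\mu_v,\omega_v\mu_v^{-1})$. We put $x=(\pi,\mu)$ and $\nu_v=\mu_v^2\omega_v^{-1}$. For unramified $\pi_v$, a refinement is an ordering of the two Hecke roots, and $\nu_v(\varpi_v)$ is their ratio. Let $\rho$ be the Galois representation of $\pi$ and $\Ad\rho$ its trace zero adjoint, a twist of $\mathrm{Sym}^2\rho$. We suppose:
\begin{itemize}
\item[(H1)] $\nu_v\neq1$ for all $v\mid p$;
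\item[(H2)] $x$ is non-critical: for $v\mid p$, the line which $\mu_v$ defines in $D_{\mathrm{pst}}(\rho|_{F_v})$ differs from the Hodge line at every embedding of $F_v$;
\item[(H3)] $H^1_f(F,\Ad\rho)=0$.
\end{itemize}
These are the conditions used to define the $\Ll$-invariant; in particular (H2) says that the submodule $D$ given by $\mu$ is regular. By Newton and Thorne \cite[\S5]{NT}, (H3) holds unless $\pi$ has CM by a subfield of $F(\mu_{p^\infty})$. In Section \ref{Refined} we recall the invariant $\Ll(x)$, and the family $x_w$ through $x=x_k$, indexed by the weights $w$ in a small polydisc $\Omega\subset\C_p^I$.

Let $\calX$ be the rigid space of even characters of $\Z_p^\times$. To $\xi(z)=\eps(z)z^j$ in $\calX$, with $\eps$ of finite order and $j\geq0$, we attach the Hecke character $\chi$ such that $\chi(\afrak)=\xi(\N\afrak)^{-1}$ for $\afrak$ prime to $p$. Thus $\chi_\infty=\N^j$, and $\chi_p=\eps\circ\N$ on units. Tate's factors $\gamma(s,\cdot)=\epsilon(s,\cdot)L(1-s,\cdot^{-1})/L(s,\cdot)$ are taken for the character $\psi$ of $\Aa_F/F$ with $\psi_\sigma(t)=e^{2\pi it}$. For a finite set $S$ of finite places containing those above $p$, put
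\[
\Lambda(x,\xi)=\prod_{\sigma\in I}\frac{\Gamma(1+j)\Gamma(k_\sigma+j)}{(2\pi i)^{k_\sigma+1+2j}}\;
\prod_{v\mid p}\frac1{\gamma(1,\chi_v)\gamma(1,\chi_v\nu_v)}\;L^S(1,\Ad\pi\otimes\chi).
\]
For unramified $\chi_v$, the number $\gamma(1,\chi_v)^{-1}$ contains the factor $1-\chi_v(\varpi_v)^{-1}$. So $\Lambda(x,1)$ has $g$ vanishing factors. Deleting them gives a non-zero number $\Lambda^*(x)$, which is an algebraic multiple of the Petersson norm. We use it as the period.

\begin{theo}\label{MainTh}
Let $F$ and $p$ be arbitrary, let $x$ satisfy (H1)--(H3), and let $S$ be large enough. For $\Omega$ small enough there is a meromorphic function $L_p(w,\xi)$ on $\Omega\times\calX$, holomorphic wherever $z\xi(z)$ has infinite order, with the following properties.
\begin{itemize}
\item[i)] Let $w=k$, or let $w\in\Omega$ be a large enough integral weight congruent to $k$ modulo a suitable integer $M$. For $\xi=\eps z^j$ with $0\leq j\leq\min_\sigma w_\sigma-2$ we have
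\[
L_p(w,\xi)=\Lambda(x_w,\xi)/\Lambda^*(x_w).
\]
These values determine $L_p$.
\item[ii)] Writing $\langle z\rangle^s=\exp(s\log_pz)$, we have
\[
L_p(k,\langle\cdot\rangle^s)=\Ll(x)\,s^g+O(s^{g+1}).
\]
\end{itemize}
\end{theo}

Multiplying by $\Lambda^*(x)/\Omega_V$ turns ii) into the formula of Conjecture \ref{MainCo} for $V=\mathrm{Ind}_F^\Q\Ad\rho(1)$, with any period $\Omega_V$. The same formula holds for the primitive $L$-function. Indeed, for $v\nmid p$ the ratio $L_v(1,\Ad\pi\otimes\chi)/L_v(1,\Ad\pi)$ is a meromorphic function of $\xi$ with value $1$ at $\xi=1$. The complex functional equation carries the statement to the other half of the critical strip, which is the half used in \cite{Ro1}. For ordinary $x$ our function is a quotient of Iwasawa functions, so it is already determined by the critical values of $\pi$. Theorem \ref{MainTh} therefore removes the hypotheses of \cite{Ro1} on $p$, on the number of primes above it, and on the weight, the conductor and the Nebentypus. It also replaces the Steinberg condition by one with no bound on the slope.

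\begin{coro}\label{CoroEll}
Let $A$ be a modular elliptic curve over $F$ without CM, semistable at the primes above $p$. Suppose that $a_v(A)^2\neq4\,\N v$ at those of good reduction. Then the conclusion of Theorem \ref{MainTh} holds for the symmetric square of $A$ and every choice of Frobenius roots.
\end{coro}

Good ordinary, supersingular and multiplicative primes may occur together here. We do not prove that $\Ll(x)\neq0$: the theorem says that the order of vanishing is exactly $g$ if and only if this is so. We also say nothing about forms which are supercuspidal at a prime above $p$.

The method of Greenberg and Stevens used in \cite{Ro1} gives only a first derivative, and we argue differently. As in \cite{Hi1,Ro1}, we start from the product of a theta series and an Eisenstein series of half-integral weight. Its Fourier coefficients are sums of $L$-values of quadratic characters, and at the trivial character they give the Eichler--Selberg trace formula. This is Zagier's observation \cite{Za}; see \cite{ST} for Hilbert modular forms. In the coefficients which we need, all primes above $p$ split in the quadratic fields that occur. By the Gross--Stark formula \cite{DKV}, the $g$-th derivative is then the geometric side of a trace formula in which each term is weighted by a Gross regulator.

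Two further steps are needed. The first is to extract from these coefficients the part belonging to $x$. For large slope this is not a continuous operation on $q$-expansions. One usually iterates differential operators $p$-adically, as in \cite{AI}. We prove instead an estimate on classical forms (Proposition \ref{Dwork}) which is only exponential in the weight, and improve it by interpolation. The second step is a Lefschetz formula (Proposition \ref{Lefschetz}) which shows that the weight on the spectral side is the $\Ll$-invariant.

Section \ref{Refined} deals with the family through $x$, and Section \ref{Half} with the forms of half-integral weight. Section \ref{Estimate} contains the estimate, from which we construct $L_p$ in Section \ref{padicL}. Section \ref{Trace} is devoted to the Lefschetz formula. We prove Theorem \ref{MainTh} ii) and Corollary \ref{CoroEll} in Section \ref{proofMT}.

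\section{Refined Hilbert modular forms}\label{Refined}

In this section we define $\Ll(x)$ and construct a Hecke operator which isolates the family through $x$. We write $\oo$ for the integers of $F$. We use multi-indices: $z^w=\prod\sigma(z)^{w_\sigma}$ and $|w|=\sum w_\sigma$, and an integer stands for a parallel weight. Otherwise $|\cdot|$ is a local or adelic module. The absolute value of $\C_p$, and supremum norms built from it, are written $\|\cdot\|$.

\subsection{The $\Ll$-invariant}

Fix an integer $n_0\equiv k\bmod2$. Let $y=(\pi,\mu)$ be any refined representation of weight $w\equiv k\bmod2$. Let $\rho_y$ correspond to $\pi\otimes|\cdot|^{(n_0-1)/2}$, with uniformizers matching geometric Frobenius elements. Put
\[
\delta_y(z)=\mu(z)|z|^{(n_0-1)/2}z^{(w+n_0-2)/2}\quad(z\in F_p^\times),\qquad
\kappa_y=(\delta_y^2\omega^{-1}z^{-n_0})|_{\oo_p^\times}=\nu z^{w-2}.
\]
The \emph{slope} of $y$ is the $p$-adic valuation of $\delta_y(p)$; it is non-negative. Local-global compatibility gives a non-zero map of $(\varphi,\Gamma)$-modules $\calR(\delta_{y,v})\to D_{y,v}:=D^\dagger_{\mathrm{rig}}(\rho_y|_{F_v})$. Condition (H2) says that its image is saturated. The quotient is then $\calR(\delta_{y,v}\nu_v^{-1}z^{1-w})$. Recall that $H^0(\calR(\delta))\neq0$ only if $\delta=z^{-i}$ with $i\geq0$.

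For a compact open subgroup $K\subset\gl(\Aa_f)$, let $\calE$ be the reduced cuspidal eigenvariety of tame level $K^p$, taken over the finitely many central characters of level $K$. See \cite{AIP}, or \cite{Bu,Ha} together with the Jacquet--Langlands correspondence. We use these standard properties.
\begin{itemize}
\item[a)] It is equidimensional of dimension $d$. It carries a pseudo-representation $\rho_y$ and a character $\delta_y$, which generate its local rings. The weight map is $y\mapsto\delta_y|_{\oo_p^\times}$.
\item[b)] Over an affinoid of weight space it is finite, through $\delta_y(p)^{-1}$, over the zero locus of a Fredholm series. All slopes are non-negative.
\item[c)] It contains the refined representations of level $K$ and weight $\equiv k\bmod2$, and classical points are Zariski dense. A point with $\rho_y$ irreducible and locally algebraic weight $w$ is classical if $\min w_\sigma$ is large in terms of its slope.
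\end{itemize}

Write $\rho,\delta,D_v$ for the objects attached to $x$. Let $\mathfrak b_v\subset\Ad D_v$ be the stabilizer of $\calR(\delta_v)$. By (H1) we have $H^0(\Ad D_v/\mathfrak b_v)=0$, so $H^1(\mathfrak b_v)\subset H^1(F_v,\Ad\rho)$. Let $H^1_x\subset H^1(F,\Ad\rho)$ consist of the classes lying in $H^1(\mathfrak b_v)$ for all $v\mid p$. The difference of the two diagonal entries is a map $\mathfrak b_v\to\calR$, and induces
\begin{equation}\label{par}
H^1_x\longrightarrow\textstyle\bigoplus_{v\mid p}H^1(\calR)=\Hom(F_p^\times,\C_p).
\end{equation}
The next proposition follows a well-known argument of \cite{BC}.

\begin{prop}\label{etale}
For any level $K$ of $x$, the weight map is \'etale at $x$, and the tangent space at $x$ is $H^1_x$. The map $H^1_x\to\Hom(\oo_p^\times,\C_p)$ is an isomorphism. No point $y$ of $\calE$ has $\rho_y=\rho$ and $\delta_y=z^{-i}\delta$ with $i\geq0$, $i\neq0$.
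\end{prop}

\begin{proof}
Where $\rho_y$ is irreducible it comes locally from a family of representations. The cohomology of $D_{y,v}(\delta_{y,v}^{-1})$ is then computed by a perfect complex in degrees $[0,2]$, compatibly with base change \cite{KPX}. Its $H^0$ is non-zero at classical points, hence at all these points. This gives the last assertion: if $i$ is non-zero at an embedding of $F_v$, neither $\calR(z^i)$ nor $\calR(\nu_v^{-1}z^{i+1-k})$ has a non-zero $H^0$.

At $x$ this $H^0$ is a line. Its dimension is therefore constant near $x$, and since $\calE$ is reduced it commutes with base change there. So a tangent vector gives a class in $H^1_x$, whose image under (\ref{par}) is the derivative of $\log\delta_y^2$. By a), the tangent space injects into $H^1_x$.

Suppose that the image of a class of $H^1_x$ is trivial on $\oo_p^\times$. The corresponding deformation of $D_v$ is an extension of de Rham modules of rank one with weights in the non-critical order, so it is de Rham (cf.\ \cite[\S2.3]{BC}). As the local components of $\pi$ are generic, $H^1_g=H^1_f$ at every finite place. Hence the class is zero by (H3). The tangent space has dimension at least $d$, so both injections are bijective.
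\end{proof}

Let $\ell_v=\log_p\circ\N_{F_v/\Q_p}$, with $\log_pp=0$. For each $v\mid p$ there is a unique class in $H^1_x$ whose image has the form $\ell_v-\sum_{v'\mid p}\Ll_{vv'}\ord_{v'}$. We define
\[
\Ll(x)=\det(\Ll_{vv'})_{v,v'\mid p}.
\]
This is the definition of Greenberg and Benois, in the form given over number fields in \cite[\S3]{Ro4}. We normalize it so that a Tate curve with periods $Q_v$ gives $\prod_v\ell_v(Q_v)/\ord_v(Q_v)$. In particular it includes the product of the residue degrees, which \cite{Ro1} counts as part of $e^*(V,D)$.

By Proposition \ref{etale} there is a unique family $x_w$, $w\in\Omega$, through $x$, with character
\[
\kappa_w(z)=\nu(z)z^{k-2}\prod_\sigma\exp\big((w_\sigma-k_\sigma)\log_p\sigma(z)\big).
\]
It does not depend on $K$, so its tame conductor divides that of $\pi$. We shrink $\Omega$ whenever needed. The slope $h$ of $x_w$ is then constant. So is the finite group of Hecke characters whose twist fixes $x_w$, by uniqueness of the family. Choose an even integer $M$, divisible by $p-1$, such that $\kappa_w=\nu z^{w-2}$ for $w\in k+M\Z^I$. Let $\calK$ be the set of those $w\in\Omega\cap(k+M\Z^I)$ for which $\min w_\sigma$ is large in terms of $h$. It is Zariski dense, and $x_w$ is classical for $w\in\calK$. With $\partial_v=\sum_{\sigma\mid v}\partial/\partial w_\sigma$, write
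\begin{equation}\label{Jacobian}
\partial_v\log\delta_{x_w}^2=\ell_v-\sum_{v'}\Ll_{vv'}(w)\ord_{v'},\qquad\Ll(w)=\det(\Ll_{vv'}(w)).
\end{equation}
Then $\Ll(w)$ is analytic on $\Omega$ and $\Ll(k)=\Ll(x)$. This description by a Jacobian goes back to Hida \cite{Hi2}; see also \cite{HJ}.

\subsection{Some Hecke operators}\label{Hecke}

Suppose that $S$ contains the primes dividing $2p$, the different, and the conductor of $\pi$. Suppose also that $S'=\{v\in S:v\nmid p\}$ is non-empty and generates the narrow class group. Fix $b\geq2$ such that $\mu$ and $\omega$ are trivial on $1+p^b\oo_p$. Let $K'\subset\gl(\Aa_f)$ be maximal outside $S$, a principal congruence subgroup at $S'$, and upper unipotent modulo $p^b$ at $p$. At $S'$ we take it small enough for $\pi$ and for the local data chosen in Sections \ref{Half} and \ref{Trace}. Put $K^1=K'\cap\Sl(\Aa_f)$.

By Chevalley's theorem \cite{Ch}, there is a modulus prime to $p$ such that every unit congruent to $1$ is the square of a totally positive unit in $K'$. Let $K\subset K'$ be defined by this congruence on the determinant. A $K^1$-invariant cusp form on $\Sl(\Aa_F)$ then extends to $\gl(F)F_{\infty,+}^\times\Sl(\Aa_F)K$, and by zero to $\gl(\Aa_F)$. So it is the restriction of a form of level $K$. We call a refined representation $y$ \emph{admissible} if it has level $K$, weight $\equiv k\bmod2$, and $\nu_y=\nu$ on $\oo_p^\times$.

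Let $\Sigma\supset S$ be the set of places where $K$ is not maximal. Choose a modulus $\Nfrak$, supported on the places $v\nmid p$ of $\Sigma$, such that each $m\equiv1\bmod\Nfrak$ is at these places a square $z^2$ with $z$ and $\diag(z,z^{-1})$ in $K_v$. Fix a power $P\equiv1\bmod\Nfrak$, $P>1$, of the cardinality of the residue field of the Galois closure of $F$ in $\C_p$.

Consider the pairs $\tau=(m,\afrak)$, where $m\in F$ is totally positive, $m\equiv1\bmod\Nfrak$, $\afrak$ is a fractional ideal prime to $\Sigma$, and $m\afrak^2$ is integral outside $p$. They form a basis of a commutative algebra $\TT$, with the Hecke relation
\[
(m,\afrak)(m',\afrak')=\sum_{\mathfrak c\,\mid\,m\afrak^2,\;m'\afrak'^2}\N\mathfrak c^{-1}\,(mm',\afrak\afrak'\mathfrak c^{-1});
\]
here $\mathfrak c$ is prime to $\Sigma$ and divisibility is meant outside $p$. Put $U=(P,\oo)$. Let $a$ be an id\`ele for $\afrak$ which is $1$ at $\Sigma$ and at infinity. A refined $y$ of level $K$ and weight $w$ defines a character of $\TT$,
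\[
e_y(\tau)=m^{w/2}\prod_{v\mid p}\mu_v(m)|m|_v^{1/2}\prod_{v\notin\Sigma}W_v^\circ(\diag(ma_v,a_v^{-1})),
\]
where $W_v^\circ$ is the normalized spherical Whittaker function. This is $\delta_y(m)$ times the eigenvalue of a Hecke operator outside $\Sigma$, so it extends analytically to $\calE$. For $i\geq0$ put $e_{y,i}(\tau)=m^ie_y(\tau)$. Then $e_{y,i}(U)=P^{|i|}\delta_y(P)$.

\begin{lemma}\label{isolate}
There is $T\in\TT\otimes\oo(\Omega)$ with the following property. Let $w\in\Omega$ and $i\geq0$, and let $y\in\calE$ have $\kappa_y=\kappa_wz^{-2i}$ and slope at most $h-|i|$. Then $e_{y,i}(T(w))$ is $1$ if $i=0$ and $y$ is a twist of $x_w$, and is $0$ otherwise.
\end{lemma}

\begin{proof}
Suppose first that $w=k$ and $e_{y,i}=e_x$. The values at the pairs $(1,\qfrak)$ give the traces of Frobenius on $\Ad\rho_y$. So $\Ad\rho_y\cong\Ad\rho$, and $\rho_y$ is a twist of $\rho$. The square of the twisting character is a quotient of central characters of level $K$. By the choice of $\Nfrak$, such a twist does not change $e_y$, and we may assume $\rho_y=\rho$.

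Now $m^i\delta_y(m)=\delta(m)$ whenever the prime-to-$p$ part of $(m)$ is a prime $\qfrak$ with $\tr\rho(\mathrm{Frob}_\qfrak)\neq0$. By Chebotarev's theorem these $m$ are dense in $F_p^\times$ if $\pi$ has no CM. If $\pi$ has CM by a quadratic character $\eta$, they are dense in the kernel of $\eta_p$. So $z^i\delta_y$ is $\delta$ or $\delta\eta_p$, and $(\rho_y,z^i\delta_y)$ is a twist of $x$. By Proposition \ref{etale}, $i=0$.

For small $\Omega$, the pairs $(y,i)$ of the statement form a finite cover of $\Omega$. The image of $\TT\otimes\oo(\Omega)$ in its ring of functions is then a product of factors indexed by the characters above $k$. By the above and Proposition \ref{etale}, the factor of $e_x$ corresponds exactly to the twists of the family $x_w$. Take for $T$ a lift of its idempotent.
\end{proof}

We replace $T$ by $T^{g+1}$. In the second case of the lemma, all multiples of $T(w)$ are then also killed by the product of $e_{y,i}$ with any polynomial of degree at most $g$ in the $\ord_v(m)$, $v\mid p$.

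\section{Forms of half-integral weight and the symmetric square}\label{Half}

In this section we define the kernel and compute its spectral expansion. We fix an integral weight $w\equiv k\bmod2$ and $\xi=\eps z^j$ with $0\leq j\leq\min w_\sigma-2$. If $F=\Q$ we exclude $\xi=1$.

\subsection{Theta series and Eisenstein series}

Put $\bn(u)=\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$, $\bd(a)=\diag(a,a^{-1})$ and $\bw=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The metaplectic group acts on Schwartz functions through the Weil representation of $t^2/4$. Up to Weil indices,
\[
\bn(u)\phi(t)=\psi(ut^2/4)\phi(t),\quad\bd(a)\phi(t)=|a|^{1/2}\phi(at),\quad\bw\phi(t)=\int\phi(t')\psi(-tt'/2)\,dt'.
\]
A \emph{section} is a smooth genuine function $f$ such that, for all $\phi$, the function $f(\bg)(\bg\phi)(0)$ transforms on the left under $\bn(u)\bd(a)$ by $\chi(a)|a|^2$. For $D\neq0$, the $D$-th Fourier coefficient of the Eisenstein series of $f$ is the product of the integrals
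\[
W_D(f_v)=\int_{F_v}f_v(\bw\bn(u))\psi_v(-Du)\,du.
\]
We write $\Delta=4D$, and $\eta$ for the character of $F(\sqrt{-\Delta})/F$. We choose the following local data.
\begin{itemize}
\item At infinity, $f$ is the holomorphic section of weight $j+\frac32$.
\item At $p$, $\phi_p$ is $\nu\chi_p^{-1}$ on $\oo_p^\times$ and zero elsewhere. The section $f_p$ is supported on the big cell. It is determined by $W_D(f_p)=\chi_p(\Delta)$ if $-\Delta\in(\oo_p^\times)^2$, and $W_D(f_p)=0$ otherwise.
\item At $v\in S'$, choose $r_1\geq1$ such that $\omega_v$ is trivial on $1+\pfrak_v^{r_1}$ and this group does not contain $-1$. Let $\phi_v$ be the characteristic function of $2(1+\pfrak_v^{r_1})$. Let $N_v^-$ be a small compact open group of lower unipotent matrices. Let $f_v$ be $1$ on $N_v^-$ and supported on its left translates by the Borel subgroup.
\item At $v\notin S$, $\phi_v$ and $f_v$ are the translates by $\bd(a_v)$ of the spherical data.
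\end{itemize}
We require $N_v^-$ to fix $\phi_v$. We also require it to fix, in each classical member of the family, the vector $W_v^\flat$ whose Kirillov function is $a^2\mapsto\omega_v(a)$ on $(1+\pfrak_v^{r_1})^2$ and zero elsewhere. This is possible uniformly, since $W_v^\flat$ is obtained from a translate of the new vector by integrating over $\bn(F_v)$ against a fixed Schwartz function.

Put $W_v^*(\Delta)=W_D(f_v)$ for $v\in S'$, and $W_v^*(\Delta)=L(2,\chi_v^2)L(1,\chi_v\eta_v)^{-1}W_D(f_v)$ for $v\notin S$. For $\Delta\neq0$, each $W_v^*(\Delta)$ is a Laurent polynomial in $\chi(\varpi_v)$ with $p$-integral coefficients, and almost all are $1$. For $v\notin S$ this is Shimura's computation \cite{Sh2}. For $v\in S'$ the integral is a finite sum of roots of unity times powers of $\chi(\varpi_v)$ and $\N v^{1/2}$. At a real place the integral is a constant times
\begin{equation}\label{archE}
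(-2\pi i)^j4^{-j}\Delta_\sigma^{j+1/2}/\Gamma(j+\tfrac32)
\end{equation}
for $\Delta_\sigma>0$, and it is zero for $\Delta_\sigma<0$. So a multiple of the Eisenstein series is
\[
E=\sum_{\Delta\gg0,\;-\Delta\in(\oo_p^\times)^2}\xi(\N\Delta)\,\N\Delta^{1/2}L^S(1,\chi\eta)\prod_{v\nmid p}W_v^*(\Delta)\;q^{\Delta/4}.
\]
For $j=0$ the series is defined by analytic continuation, and it is still holomorphic. Indeed $L^S(s,\chi\eta)$ has a pole at $1$ only if $\chi\eta=1$. For $F=\Q$ this forces $\xi=1$. For $F\neq\Q$ it forces $\Delta\ll0$, and the pole is cancelled by $d\geq2$ archimedean zeros.

Write $w-2-j=2r+\lambda$ with $\lambda\in\{0,1\}^I$. Let $\Theta=\sum_{t\in F}\phi(t)t^\lambda q^{t^2/4}$, and let $\mathrm d^i$ be the operator $q^m\mapsto m^iq^m$. Our kernel is $4^r\mathrm d^r\Theta\cdot E$. With $\Delta=4m-t^2$, its $m$-th coefficient is
\begin{equation}\label{defG}
\begin{split}
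G(\tau;w,\xi)&=\sum_t\nu(t)t^{w-2}\,\xi(\N(\Delta/t))\,H(t,\tau,\chi),\\
H(t,\tau,\chi)&=\N\Delta^{1/2}L^S(1,\chi\eta)\prod_{v\nmid p}\phi_v(t)W_v^*(\Delta).
\end{split}
\end{equation}
The sum is finite. It runs over the $t\in F\cap\oo_p^\times$ with $\Delta\gg0$ and $-\Delta\in(\oo_p^\times)^2$. The last condition is automatic if $m\in p\oo_p$. We extend all functions of $\tau$ linearly to $\TT$.

\subsection{The spectral expansion}

For a $q$-expansion, $\|\cdot\|$ is the supremum over its coefficients.

\begin{prop}\label{Zagier}
We have $4^r\mathrm d^r\Theta\cdot E=\sum_{0\leq i\leq r}\mathrm d^iG_i$, where $G_i$ is a holomorphic cusp form of weight $w-2i$ on a congruence subgroup depending only on $\eps$ and $\afrak$. Moreover:
\begin{itemize}
\item[i)] $\|G_i\|\leq C^{|w|}\|E\|$, with $C$ independent of $w$ and $j$.
\item[ii)] For $\tau=(m,\afrak)$ with $m$ close enough to $0$ in $F_p$, the $m$-th coefficient of $G_i$ is a finite sum $\sum_yc_{y,i}\,e_y(\tau)$. Here $y$ runs over admissible representations of weight $w-2i$ up to twist, and $c_{y,i}$ is a polynomial of degree at most $g$ in the $\ord_v(m)$, $v\mid p$, independent of $\afrak$.
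\item[iii)] Let $w\in\calK\cup\{k\}$ and $y=x_w$. There is $c\neq0$, independent of $w$ and $\xi$, such that
\[
c_{y,0}=c\prod_\sigma\frac{\Gamma(w_\sigma+j)}{(2\pi i)^j\Gamma(w_\sigma)}\prod_{v\mid p}\frac{\gamma(1,\nu_{y,v})}{\gamma(1,\chi_v\nu_{y,v})}\cdot\frac{L^S(1,\Ad\pi_y\otimes\chi)}{L^S(1,\Ad\pi_y)}.
\]
\end{itemize}
\end{prop}

\begin{proof}
The decomposition is the usual one for a quasi-modular form. The form $G_i$ is a multiple of the Rankin--Cohen bracket of $\Theta$ and $E$ of order $r-i$. Brackets of non-zero order are cuspidal. So is $\Theta E$, because its constant term $(\bg\phi)(0)f(\bg)$ vanishes identically at the places of $S'$. The stabilizers of the finite local data do not depend on $j$, which gives the claim on the level.

The formula for the holomorphic projection writes $G_i$ as a rational combination of the series $\mathrm d^{n-i}(\mathrm d^{r-n}\Theta\cdot E)$, $i\leq n\leq r$. The denominators divide $\prod_\sigma(2^{w_\sigma}w_\sigma!)^4$. This proves i). Since $G_i$ is a multiple of the form $G_0$ of weight $w-2i$, it remains to treat $G_0$. It is the holomorphic projection of the kernel, with $\mathrm d$ replaced by the Maass--Shimura operator. Below, $\doteq$ means equality up to a non-zero constant independent of $w$, $\xi$, $\tau$ and the representation.

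\emph{Passage to $\gl$.} Let $\Res$ be restriction from $\gl$ to $\Sl$. The spaces $\Res\pi'$ span the cusp forms on $\Sl$ \cite{LL}. By Fourier inversion in the determinant, an inner product on $\Sl$ is a sum of inner products on $\mathrm{PGL}_2$ twisted by Hecke characters. So $\Res\pi'$ and $\Res\pi''$ are orthogonal unless $\pi''$ is a twist of $\pi'$. Also $\Res\Res^*\doteq\#X(\pi')$ on $\Res\pi'$, where $X(\pi')$ is the group of self-twists. Let $W_{\pi'}$ be the finite Whittaker function of $\Res^*G_0\in\pi'$, taken for $\afrak=\oo$. The coefficient we want is then
\[
\doteq\sum_{\pi'\text{ up to twist}}\#X(\pi')^{-1}\,m^{w/2}\,W_{\pi'}(\diag(ma,a^{-1})).
\]
Unfolding the Eisenstein series as in \cite{GJ}, the product of $G_0$ with a holomorphic form in $\pi'$ with Whittaker function $W$ is
\[
\int_{\bn(\Aa_F)\backslash\Sl(\Aa_F)}\overline{W(\bg)}\,(\bg\phi)(2)\,f(\bg)\,d\bg,
\]
times the normalizing factor of $E$. For $j=0$ this holds by analytic continuation; the local integrals converge. With the factor $L^S(2,\chi^2)$ included in $E$, the places outside $S$ give $L^S(1,\Ad\pi'\otimes\chi)$. The Petersson product on $\pi'$ is $\doteq L^S(1,\Ad\pi')$ times the product of the $L^2$ products in the Kirillov models at the remaining places. It remains to compute the factors at these places.

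\emph{Real places.} We drop the index $\sigma$ and write $[A]_n=A(A-1)\cdots(A-n+1)$. The Maass--Shimura operator of order $r$ in weight $\lambda+\frac12$ multiplies $q$ by $\sum_n\binom rn[r+\lambda-\frac12]_n(-4\pi\,\mathrm{Im}\,z)^{-n}$. So the integral is
\[
\doteq2^{w-j}\frac{\Gamma(w-1)}{(4\pi)^{w}}\sum_n(-1)^n\binom rn\frac{[r+\lambda-\frac12]_n}{[w-2]_n}.
\]
By Vandermonde's identity the sum is $[j+r+\frac12]_r/[w-2]_r$. By the duplication formula this is $\doteq2^{-w-j}\Gamma(w+j)/\big(\Gamma(j+\frac32)\Gamma(w-1)\big)$. We divide by the Kirillov norm $\Gamma(w)(4\pi)^{-w}$ and by the constant in (\ref{archE}). This leaves $\Gamma(w+j)/\big((-2\pi i)^j\Gamma(w)\big)$.

\emph{Places of $\Sigma$ prime to $p$.} The factor does not depend on $m$, by the choice of $\Nfrak$. For $\pi'$ in the family and $v\in S'$, the local integral is $\doteq$ the product with $W_v^\flat$, since $N_v^-$ fixes $\phi_v$ and $W_v^\flat$. So the factor is $\doteq W_v^\flat(1)=1$.

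\emph{Places above $p$.} Evaluating a given smooth vector at $\diag(m,1)$ amounts to taking its product with a vector $W_m$, whose Kirillov function is the normalized characteristic function of a small neighbourhood of $m$. On the compact support of $u\mapsto f_v(\bw\bn(u))$, the element $\bn(u)$ acts on $W_m$ by $\psi(mu)$. Integrating over $\bg=\bd(a)\bw\bn(u)$, we find the factor
\[
\doteq\int\chi_v(a)\widehat\Psi(a)\,\overline{W_m(\bd(a)\bw)}\,d^\times a,\qquad\widehat\Psi(a)=\int\Psi(t)\psi(-at)\,dt,
\]
where $\Psi(t)=\phi_v(t)W_{m-t^2/4}(f_v)$. For small $m$, the function $\Psi$ is $\chi_v(-1)\chi_v\nu_v$ on $\oo_v^\times$ and zero elsewhere. In particular $a$ stays in a fixed compact subset of $F_v$.

By the local functional equation \cite{JL}, the Mellin transforms of $u\mapsto\overline{W_m(\diag(u,1)\bw)}$ are given by the $\gamma$-factors of the twists of the dual of $\pi'_v$. Apart from their poles, these contribute only where $|mu|$ is bounded below, uniformly in the neighbourhood of $m$. If $\pi'_v$ is supercuspidal there are no poles, and the factor vanishes for small $m$. Otherwise each $\gamma$-factor is a product of two Tate factors, and taking residues gives
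\[
\overline{W_m(\bd(a)\bw)}\doteq\sum_{\mu'}\gamma(1,\nu')\,\nu'(a)|a|\;\mu'(m)|m|^{1/2}
\]
for small $m$. The sum is over the refinements $\mu'$ of $\pi'_v$, and $\nu'$ is the corresponding ratio. If $\nu'=1$ the pole is double, and $\gamma(1,\nu')$ is replaced by an affine function of $\ord_v(ma^2)$. Finally Tate's functional equation gives
\[
\int(\chi_v\nu')(a)|a|\widehat\Psi(a)\,d^\times a=\gamma(1,\chi_v\nu')^{-1}\int\Psi(t)(\chi_v\nu')^{-1}(t)\,d^\times t.
\]
This vanishes unless $\nu'=\nu_v$ on units, and it is then $\doteq\chi_v(-1)/\gamma(1,\chi_v\nu')$.

A representation which contributes therefore has a $K^1$-invariant form in its restriction. By Section \ref{Hecke} it has a twist of level $K$. This proves ii). For iii), multiply the local factors and use $\chi_p(-1)=(-1)^{jd}$. The refinements of $\pi_y$ which give twists of $y$ form an orbit under $X(\pi_y)$. So $\#X(\pi_y)^{-1}$ is replaced by the inverse of the order of the stabilizer of $y$, which is constant in the family.
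\end{proof}

\section{An estimate for the operator $U_p$}\label{Estimate}

In this section we bound the resolvent of $U_p$ on classical forms of all weights at once. We use Dwork operators on a small affine piece of the Hilbert modular variety, together with Coleman's device \cite{Co} of dividing by forms congruent to $1$. No moduli space in characteristic $p$ is needed, so ramification of $p$ plays no role. For a power series put $\|\sum c_nX^n\|_\varrho=\sup\|c_n\|\varrho^n$.

\begin{prop}\label{Dwork}
Fix a principal congruence subgroup of $\Sl(\oo)$ and $m\in F$. There is a constant $C$, and for each $\varrho>0$ a constant $C_\varrho$, with the following property. For every holomorphic form $G=\sum a(l)q^l$ on this group, of any weight $w\geq0$, we have
\[
\sum_{n\geq0}a(mP^n)X^n=Z_1(X)/Z_0(X),
\]
where $Z_0$ and $Z_1$ are entire, $Z_0(0)=1$, and $\|Z_1\|_\varrho\leq C_\varrho\,C^{|w|}\|G\|$.
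\end{prop}

It is essential that $C$ does not depend on $\varrho$.

\begin{proof}
Let $L$ be the completion of the Galois closure of $F$ in $\C_p$, with integers $\oo_L$ and uniformizer $\varpi$. The forms of weight $w$ have a basis with coefficients in that Galois closure and bounded denominators \cite{Sh1}. Our $Z_0$ will depend only on $w$, and $Z_1$ will be linear in $G$. So we may assume that $G$ has coefficients in $L$.

Let $\lfrak$ be a fractional ideal containing $m$ and all the exponents. Consider the bounded series over $L$ whose exponents lie in $\lfrak$ and are zero or totally positive. The norm $\|\cdot\|$ is multiplicative on this ring. Let $\calQ$ be its completed fraction field. The map $V:q^l\mapsto q^{Pl}$ lifts the $P$-th power map of the residue field of $\calQ$.

\emph{Step 1: coordinates.} Choose totally positive elements $l_0\in P\lfrak$ and $l_1,\dots,l_d\in\lfrak$, the latter forming a basis of $\lfrak/P\lfrak$. Put $\theta(z)=\sum_{t\in1+4P\oo}q^{t^2}$ and $x_i=\theta(l_iz)/\theta(l_0z)$. These are modular functions of norm $1$, and $x_i\in q^{l_i}V(\calQ)$. The basis dual to the $l_i$ gives derivations $\partial_i$ of the residue field with $\partial_i\bar x_i=\bar x_i$ and $\partial_i\bar x_{i'}=0$ for $i'\neq i$. So the differentials of the $\bar x_i$ are independent. Hence the monomials $x^\alpha$, $0\leq\alpha_i<P$, are linearly independent over $V(\calQ)$.

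\emph{Step 2: weights.} Let $u'_\sigma$ be a multiple of $\mathrm d^\sigma x_1$ of norm $1$. It is a meromorphic form of weight $2\sigma$. Then $u_\sigma=(u'_\sigma)^P/V(u'_\sigma)$ has weight $2(P-1)\sigma$ and is congruent to $1$ modulo $\varpi$. Write $w=w_0+2(P-1)n$ with $0\leq w_{0,\sigma}<2(P-1)$. For each of the finitely many $w_0$ that occur, fix a meromorphic form $u_0\in\calQ$ of weight $w_0$ and norm $1$. Put
\[
u=u_0\prod_\sigma u_\sigma^{n_\sigma},\qquad f=G/u,\qquad e=u/V(u).
\]
All the functions $f$, $x_i$, $V(x_i)$, $u_\sigma/V(u_\sigma)$ and $u_0/V(u_0)$ are modular of one fixed level. They generate a subfield $\mathcal F\subset\calQ$ which is finitely generated and of transcendence degree $d$ over $L$. On a toroidal compactification, $G$ is a regular section of the automorphic line bundle of weight $w$. So the polar divisor of $f$ is at most $1+|w|$ times a fixed divisor.

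\emph{Step 3: a Dwork operator.} The valuation of $\mathcal F$ has uniformizer $\varpi$. By Step 1, its residue field is separable over that of $L(x_1,\dots,x_d)$. Its valuation ring is therefore $A_{(\varpi)}$, for a domain $A$ which is \'etale over $\oo_L[x_1,\dots,x_d]$ and in which $\varpi$ is prime. Localizing $A$, we arrange that $V(x_i)$ and $u_0/V(u_0)$ lie in $A$, that $u_\sigma/V(u_\sigma)\in1+\varpi A$, and that every $f$ lies in $A[1/p]$.

Let $A^\dagger\subset\calQ$ be the weak completion of $A$; for its properties see \cite{Pu}. Since $A$ is \'etale, $V:\oo_L[x]\to A^\dagger$ extends uniquely to a lift of Frobenius on $A^\dagger$. By the uniqueness in Hensel's lemma, this lift is $V$. The monomials $x^\alpha$ form a basis of $A^\dagger$ over $V(A^\dagger)$, because they do so modulo $\varpi$. Define $\mathcal U(\sum x^\alpha V(f_\alpha))=f_0$. Comparing with the decomposition of $G=V(u)\,ef$ by exponents modulo $P\lfrak$, we obtain
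\begin{equation}\label{Un}
\sum_la(P^nl)q^l=u\cdot(\mathcal U\circ e)^n(f).
\end{equation}

\emph{Step 4: Fredholm theory.} Fix generators of $A$. For rational $\epsilon>0$ let $A_\epsilon\subset A^\dagger[1/p]$ be the image of the Tate algebra of radius $p^\epsilon$ in these generators, with the quotient norm. We have $\mathcal U(V(f_1)f_2)=f_1\,\mathcal U(f_2)$. Such an operator is compact on $A_\epsilon$ for all small $\epsilon$ \cite[\S5]{Pu}. For small $\epsilon$ the elements $u_\sigma/V(u_\sigma)$ have norm at most $1$ in $A_\epsilon$. Fix such an $\epsilon$. Then multiplication by $e$ is bounded independently of $w$.

Let $Z_0=\det(1-X\,\mathcal U\circ e)$. By Serre's estimate \cite[\S6]{Se}, the coefficient of $X^n$ in $Z_0\cdot(1-X\,\mathcal U\circ e)^{-1}$ is bounded by the product of the $n$ largest row norms of $\mathcal U\circ e$. These row norms tend to zero uniformly in $w$. Extend the functional ``coefficient of $q^m$'' to $\calQ$ with norm at most $1$, by the Hahn--Banach theorem. Then (\ref{Un}) gives an entire series $Z_1$ with $\|Z_1\|_\varrho\leq C_\varrho\|f\|_{A_\epsilon}$.

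\emph{Step 5: comparison of norms.} Since $\|f\|=\|G\|$, it remains to show that $\|f\|_{A_\epsilon}\leq C^{1+|w|}\|f\|$. Take the normalization of a projective closure of $\mathrm{Spec}\,A$ over $\oo_L$. Its section ring $R=\bigoplus R_n$ is a finitely generated normal domain, and $\mathrm{Spec}\,A$ is the locus where some $s_0\in R_1$ does not vanish. By Step 2, there is $n=O(1+|w|)$ such that, after scaling $f$, the element $s=fs_0^n$ lies in $R_n$ and not in $\varpi R_n$. Finite generation gives $\|f\|_{A_\epsilon}\leq C^{1+n}$.

Each component $Y$ of the special fibre defines a valuation $\sum s_n\mapsto\min_n(\ord_Y(s_n)+n)$ on $R$. It is divisorial and centred at the maximal ideal containing $\varpi$ and $R_{>0}$. The local ring there is excellent and normal, hence analytically irreducible. The theorem of Izumi and Rees \cite{HS} says that any two divisorial valuations centred on such a ring are bounded by constant multiples of each other. As $s\notin\varpi R_n$, we have $\ord_Y(s)<\ord_Y(\varpi)$ for some $Y$. Hence $\ord_Y(s)=O(1+n)$ for every $Y$. Applied to the component $\mathrm{Spec}\,A/\varpi$, this gives $\|f\|\geq C^{-1-n}$.
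\end{proof}

\section{The $p$-adic $L$-function}\label{padicL}

In this section we interpolate the coefficients (\ref{defG}) and prove Theorem \ref{MainTh} i). Each character $\eta$ in (\ref{defG}) is totally odd and trivial at the primes above $p$. We need two results about such characters.

\begin{theo}[\cite{DR}, \cite{Sp2}, \cite{DKV}]\label{GS}
There is a meromorphic function $L_p(\eta,\xi)$ on $\calX$ equal to $L^{(p)}(0,\chi^{-1}\eta)$ at $\xi=\eps z^j$, $j\geq0$. Let $c_0$ be a value of infinite order of the cyclotomic character of $F$, and put $\Xi(\xi)=1-c_0^2\xi(c_0)^2$. Then $\Xi(\xi)L_p(\eta,\xi)$ is holomorphic, and bounded independently of $\eta$. Moreover
\[
L_p(\eta,\langle\cdot\rangle^s)=\Ll(\eta)\,L(0,\eta)\,s^g+O(s^{g+1}),\qquad\Ll(\eta)=\det(\Ll_{vv'}(\eta)).
\]
Here we embed $F(\sqrt{-\Delta})$ in $F_p$, and the matrix is defined by the identities $\ell_v=\sum_{v'}\Ll_{vv'}(\eta)\ord_{v'}$ on the $p$-units of relative norm $1$.
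\end{theo}

For any $\xi\in\calX$ we read $\chi(\varpi_v)$ as $\xi(\N v)^{-1}$ when $v\nmid p$. Let $\mathfrak f$ be the product of the conductor of $\eta$ and the prime-to-$p$ part of the different. Summing over the same $t$ as in (\ref{defG}), we define on $\Omega\times\calX$
\begin{equation}\label{defJ}
\begin{split}
J(\tau;w,\xi)=\sum_t{}&\kappa_w(t)\,\xi(\N(\Delta/t))\,\chi(\mathfrak f)\,\frac{L_p(\eta,\xi)}{L(0,\eta)}\,\N\Delta^{1/2}L^{(p)}(1,\eta)\\
&\times\prod_{v\in S'}L(1,\chi_v\eta_v)^{-1}\prod_{v\nmid p}\phi_v(t)W_v^*(\Delta).
\end{split}
\end{equation}
Since $\Delta$ and $\mathfrak f$ are prime to $p$, the functional equation shows that $\N\Delta^{1/2}L^{(p)}(1,\eta)/L(0,\eta)$ is a fixed constant times a $p$-adic unit. So every term of $\Xi J$ is holomorphic, and bounded independently of $t$ and $\tau$.

Let $\gamma_v^*$ be the value of $(1-\chi_v(\varpi_v)^{-1})\gamma(1,\chi_v)$ at $\chi_v=1$, taken along unramified characters. At a real place, $\gamma(1,\chi_\sigma\eta_\sigma)^{-1}=2\,j!/(2\pi i)^{j+1}$. Dividing the functional equation of $\chi\eta$ by that of $\eta$, we get, at the points of Section \ref{Half},
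\begin{equation}\label{JG}
J(\tau;w,\xi)=\Big(\frac{j!}{(2\pi i)^j}\Big)^d\prod_{v\mid p}\frac{\gamma_v^*}{\gamma(1,\chi_v)}\cdot G(\tau;w,\xi).
\end{equation}
The same computation shows that the corresponding multiple of $\Xi(\xi)E$ has bounded norm.

For $i\geq0$ let $\Pi_i(w,X)$ be the Fredholm series for $\delta_y(P)$ over the finitely many weights with $\kappa_y=\kappa_wz^{-2i}$. All these weights lie in one affinoid. Hence
\[
\Pi(w,X)=\prod_{i\geq0}\Pi_i(w,P^{|i|}X)^{g+1}
\]
is an entire series over $\Omega$.

\begin{prop}\label{entire}
For every $\tau$, the series $\Xi(\xi)\,\Pi(w,X)\sum_{n\geq0}J(\tau U^n;w,\xi)X^n$ is holomorphic on $\Omega\times\calX\times\Aa^1$.
\end{prop}

\begin{proof}
Let $f_n(w,\xi)$ be the coefficient of $X^n$. The $f_n$ are uniformly bounded. We must show that on each affinoid they decay faster than any geometric sequence.

Fix a component of $\calX$, and a point $\eps z^2$ in it. For $a=(a_0,(a_\sigma))$ put
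\[
j=2+Ma_0,\qquad\xi=\eps z^j,\qquad w_\sigma=k_\sigma+M(1+a_0+a_\sigma).
\]
After multiplying $M$ by a power of $p$, this defines an analytic map on the polydisc $\|a\|\leq p^2$. We shrink $\Omega$ so that the unit polydisc maps onto the product of $\Omega$ and a small disc in $\calX$.

Let $a\in\Z_{\geq0}^{1+d}$. Then $j\leq\min w_\sigma-2$, so Proposition \ref{Zagier} applies. By its part ii), the series $\sum J(\tau U^n)X^n$ is rational. Its poles have order at most $g+1$ and lie among the points $e_{y,i}(U)^{-1}$. So $\sum f_n(a)X^n$ is entire. We now apply Proposition \ref{Dwork} to each $G_i$, using part i). The norm $\|\cdot\|_\varrho$ is multiplicative on quotients of entire series, and $\|Z_0\|_\varrho\geq1$. We obtain
\[
\|f_n(a)\|\leq C_\varrho\,C^{|a|}\varrho^{-n},
\]
with $C$ independent of $\varrho$.

Write $f_n=\sum_\beta c_\beta\,\beta!\binom a\beta$ as a Newton series. Boundedness on the polydisc of radius $p^2$ gives $\|c_\beta\|\leq Cp^{-2|\beta|}$. On the other hand $\beta!\,c_\beta$ is an iterated difference of the values $f_n(a)$ with $0\leq a\leq\beta$. This gives $\|c_\beta\|\leq C_\varrho(pC)^{|\beta|}\varrho^{-n}$. Choose $\vartheta\in(0,1)$ with $(pC)^\vartheta\leq p^{2(1-\vartheta)}$. A weighted geometric mean of the two bounds shows that $\|f_n\|\leq C'_\varrho\varrho^{-\vartheta n}$ on the unit polydisc. Since $\vartheta$ does not depend on $\varrho$, this is the required decay over the small disc in $\calX$. As the $f_n$ are uniformly bounded, the three circles inequality extends it to every closed disc in the component.
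\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTh} i)]
Let $T$ be as in Section \ref{Hecke}, and put $\mathsf a(w)=\delta_{x_w}(P)$ and $Z(X)=\Xi\sum_nJ(TU^n)X^n$. Shrinking $\Omega$, we can write $\Pi$ on the disc $\|X\|\leq\|\mathsf a\|^{-1}$ as a unit times a monic polynomial $Q\in\oo(\Omega)[X]$. By Proposition \ref{entire}, $QZ$ is holomorphic on this disc.

At the points of Theorem \ref{MainTh} i), Proposition \ref{Zagier} and Lemma \ref{isolate} show that the only pole of $Z$ in the disc is at most a simple one at $\mathsf a^{-1}$. So the remainder of $(1-\mathsf aX)QZ$ in the Weierstrass division by $Q$ vanishes at these points. They are Zariski dense, so $(1-\mathsf aX)Z$ is holomorphic on the disc. Evaluating it at $X=\mathsf a^{-1}$ shows that the limit
\begin{equation}\label{limit}
L_p(w,\xi)=c^{-1}\lim_{n\to\infty}\mathsf a(w)^{-n}J(TU^n;w,\xi)
\end{equation}
exists, uniformly on affinoids after multiplication by $\Xi$. The interpolation formula follows from (\ref{JG}) and Proposition \ref{Zagier} iii). In the excluded case $F=\Q$, $\xi=1$, both sides are zero. Uniqueness follows from density.
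\end{proof}

If $h=0$, formula (\ref{limit}) shows that $\Xi L_p$ is bounded, as claimed in the introduction.

\section{A trace formula with regulators}\label{Trace}

In this section $F\neq\Q$. We compute in two ways the trace of a Hecke operator against $dU_1\wedge\dots\wedge dU_g$, where $d$ is the derivative in the weight. Such traces of differential forms are familiar from the theory of residues \cite{Li}.

\subsection{The mass formula}

Let $B$ be a quaternion algebra over $F$ which is split at all finite places and at no more than one real place. It is a division algebra. Let $X$ be a point if $B$ is definite, and the upper half plane otherwise. Let $\Gamma\subset B^\times$ consist of the elements of totally positive norm. Let $\Iw\subset\Sl(\oo_p)$ be the group of matrices which are upper triangular modulo $p^b$. Put
\[
\calY=\{\bg\in\gl(\Aa_f):\det\bg\in F,\ \det\bg\gg0\}/K^{1,p}\Iw.
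\]
The group $\Gamma$ acts freely on $X\times\calY$. The quotient is the compact arithmetic quotient of level $K^{1,p}\Iw$ for the norm one group of $B$.

Take $\chi=1$. For $v\nmid p$ there is a Schwartz function $\phi'_v$ on the trace zero matrices such that $f_v(\bg)=(\bg\phi'_v)(0)$ in the Weil representation of the determinant form. For $v\notin S$ it is the translate of the standard function. For $v\in S'$, this condition prescribes the push-forward of the Fourier transform of $\phi'_v$ under the determinant. It can be met because the determinant is a surjective submersion away from $0$. Conjugating $\phi'_v$ does not change $f_v$. So for $v\in S'$ we may average $\phi'_v$ over conjugation by matrices whose determinants represent $F_v^\times/F_v^{\times2}$. Define
\[
\Phi_\tau(\bg)=\mathbf 1_{\Iw\diag(m,1)\Iw}(\bg_p)\prod_{v\nmid p}\phi_v(\tr\bg_v)\,\phi'_v(\bg_v-\tfrac12\tr\bg_v)
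\]
if $\det\bg=m$, and $\Phi_\tau(\bg)=0$ otherwise. For $v\notin S$ the local factor is $|a_v|^2$ times the characteristic function of $a_v^{-1}M_2(\oo_v)$.

From now on $m$ is close to $0$ in $F_p$. For $t\in\oo_p^\times$, let $\alpha\in\oo_p^\times$ and $\beta=m/\alpha$ be the two roots in $F_p$ with sum $t$.

\begin{lemma}\label{mass}
There is $c'\neq0$ with the following property. If $t\in F\cap\oo_p^\times$ and $4m-t^2\gg0$, then
\[
\sum_{(\gamma,\sx)}\Phi_\tau(\sx^{-1}\gamma\sx)=c'H(t,\tau,1).
\]
The sum is over the $\Gamma$-orbits of pairs in $\Gamma\times\calY$ with $\gamma$ of trace $t$ and norm $m$.
\end{lemma}

\begin{proof}
This is Siegel's mass formula for the representations of $\Delta/4$ by the trace zero part of $B$. The sum is an orbital integral for the norm one group. The function $\Phi_\tau$ is invariant under conjugation by $\diag(\oo_v^\times,1)$ for $v\notin S'$, and $S'$ generates the narrow class group. So our averaging makes it, up to a constant, the orbital integral of a single conjugacy class of $B^\times/F^\times$.

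The centralizer is the torus $F(\gamma)^\times/F^\times$, which has Tamagawa number $2$ \cite{We}. The integral is therefore a constant times the product of the local densities at $\Delta/4$, regularized by $L^S(1,\eta)$. At a real place the density is a constant times $\Delta_\sigma^{1/2}$. At $v\nmid p$ it is $\phi_v(t)W_{\Delta/4}(f_v)$ up to a fixed constant, by Fourier inversion. At $p$, the elements of trace $t$ in the double coset form the $\Iw$-conjugacy class of $\diag(\beta,\alpha)$. Since $\alpha-\beta$ is a unit, the density there is constant.
\end{proof}

\subsection{The Lefschetz formula}

For an integral weight $w\equiv k\bmod2$, put $\kappa=\nu z^{w-2}$ on $\oo_p^\times$. Summing over the same $t$ as in (\ref{defG}), define
\[
A(\tau,w)=\sum_t\frac{\kappa(\alpha)H(t,\tau,1)}{\N(1-\beta/\alpha)},\qquad
A^\sharp(\tau,w)=\sum_t\Ll(\eta)\frac{\kappa(\alpha)H(t,\tau,1)}{\N(1-\beta/\alpha)}.
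\]

\begin{prop}\label{Lefschetz}
Let $\min w_\sigma$ be large in terms of $h$, and let $n\to\infty$.
\begin{itemize}
\item[i)] Let $0\leq h'\leq h$ and $T_1\in\TT\otimes\C_p$. Suppose that $e_y(T_1)=0$ for all admissible $y$ of weight $w$ and slope at most $h'$. Then $A(T_1U^n,w)$ and $A^\sharp(T_1U^n,w)$ are $o(\|P\|^{h'n})$.
\item[ii)] For $w\in\calK$ we have $A^\sharp(T(w)U^n,w)=\Ll(w)\,A(T(w)U^n,w)+o(\|P\|^{hn})$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: the complex.} Extend $\kappa$ to a character of $F_p^\times$. For $\sx\in\calY$ consider the cone of row vectors $F_p^\times(p^b\oo_p,1)\sx_p^{-1}$. Let $\mathcal A_\sx$ be the Banach space of functions on it which are homogeneous of degree $\kappa$, and whose value at $(p^bz,1)\sx_p^{-1}$ lies in the Tate algebra in the $\sigma(z)$. An element $\gamma$ maps $\mathcal A_\sx$ to $\mathcal A_{\gamma\sx}$ by right translation. With singular chains on $X$, put
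\[
\calC=\Big(C_\bullet(X)\otimes\bigoplus_{\sx\in\calY}\mathcal A_\sx\Big)_\Gamma.
\]
Let $T_\tau$ send a function in $\mathcal A_\sx$ to the sum over $\sy$ of $\Phi_\tau(\sy^{-1}\sx)$ times its restriction to the cone of $\sy$. In the same way, the double cosets of $\bd(\varpi_v)$ for $v\mid p$, and of $\diag(P,1)$, define operators $U_v$ and $U$. All these operators commute with each other and with the boundary $\partial$, and $T_\tau U=T_{\tau U}$. Since $m$ is small, we can write $T_\tau=T'_\tau\prod_vU_v$, where $T'_\tau$ still shrinks the cones strictly at every $v\mid p$.

Adjoin anticommuting variables $\zeta_v$, $v\mid p$, of the same degree as $\partial$. On $\calC[\zeta]$ put
\[
\DD=\partial+\sum_v\zeta_vU_v,\qquad\text{so that }\DD^2=0.
\]
Take an equivariant triangulation of $X\times\calY$. Its simplicial complex $\calC_0$ is a finite sum of spaces $\mathcal A_\sx$, and it is a deformation retract of $\calC$. Using subdivision, we choose the retraction and the homotopy with integer coefficients, preserving $\sx$, and moving supports in $X$ by a bounded distance. The homological perturbation lemma gives a differential on $\calC_0[\zeta]$ and inverse homotopy equivalences $\mathsf i:\calC_0[\zeta]\to\calC[\zeta]$ and $\mathsf r:\calC[\zeta]\to\calC_0[\zeta]$. They are finite expressions in the retraction data and the $\zeta_vU_v$. For an operator $Z$ containing a factor $T'_\tau$, the operator $\mathsf rZ\mathsf i$ is compact, and we let $\Tr(Z)$ be its supertrace. It vanishes on graded commutators with $\DD$.

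Now deform $\kappa$ to $\kappa(1+\epsilon\ell_v)$ with $\epsilon^2=0$. For each singular simplex $c$ and each $\sx$, choose an analytic function $s_v(c,\sx)$ on the cone of $\sx$ which increases by $\ell_v(z)$ when the vector is multiplied by $z$. This can be done equivariantly, because $\Gamma$ acts freely. Multiplication by $1+\epsilon s_v$ trivializes the deformed spaces, and the differential becomes $\DD+\epsilon\theta_v$ with $\theta_v=[\DD,s_v]$. Order the primes above $p$, and define scalars $L(\tau)$ and $L^\sharp(\tau)$ by
\[
\Tr\Big(T'_\tau\prod_v(-\zeta_vU_v)\Big)=L(\tau)\prod_v(-\zeta_v),\qquad
\Tr\Big(T'_\tau\prod_v\theta_v\Big)=L^\sharp(\tau)\prod_v(-\zeta_v).
\]
The number $L(\tau)$ is the usual Lefschetz number of $T_\tau$. We claim that
\begin{equation}\label{geom}
L(\tau)=c'A(\tau,w),\qquad L^\sharp(\tau)=c'A^\sharp(\tau,w).
\end{equation}

\emph{Step 2: the term of a conjugacy class.} A diagonal entry in either trace comes from a path that leads from a simplex $(c,\sx)$ to $\gamma^{-1}(c,\sx)$, for some $\gamma\in\Gamma$ of norm $m$. The cones along the path are nested. Every $\sy$ on the path satisfies $\sy_p^{-1}\gamma\sy_p\in\Iw\diag(m,1)\Iw$. So $\gamma$ has eigenvalues $\alpha,\beta$ as above. Writing $\gamma=\sx_0\diag(\beta,\alpha)\sx_0^{-1}$ at $p$, the path stays in
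\[
\calY_\gamma=\{\sy\in\calY:\sy_p\in\sx_0\diag(F_p^\times,F_p^\times)\Iw\}.
\]
All these cones contain the eigenvector $e_\gamma=(0,1)\sx_0^{-1}$.

The entry is the operator $\gamma$ on $\mathcal A_\sx$, composed with multiplication by a function of degree $0$. In a coordinate centred at the fixed point it is triangular. Its trace is the value of that function at $e_\gamma$, times
\[
\kappa(\alpha)\sum_{i\geq0}(\beta/\alpha)^i=\kappa(\alpha)/\N(1-\beta/\alpha).
\]
So the class of $\gamma$ contributes this factor times a trace $\Tr_\gamma$ on the scalar complex $C_\bullet(X\times\calY_\gamma)[\zeta]$. On that complex $U_v$ is a shift, and $s_v$ is replaced by its value at $e_\gamma$. Explicitly, $\Tr_\gamma(Z)$ is the signed sum of the coefficients of $\gamma^{-1}(c,\sx)$ in $\mathsf rZ\mathsf i(c,\sx)$, over the simplices modulo the centralizer $\Gamma_\gamma$. It is a finite sum for $Z=T'_\tau Z_1$ whenever $Z_1$ is $\Gamma_\gamma$-equivariant, preserves $\sx^p$, and moves supports by a bounded amount. It again vanishes on commutators with $\DD$.

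\emph{Step 3: hyperbolic classes.} Suppose that $X$ is the upper half plane and $\gamma$ is hyperbolic. Let $\mathsf t_u$, $u\geq0$, be the translation of length $u$ along the axis of $\gamma$, in the direction of $\gamma$. It commutes with $\Gamma_\gamma$ and with the Hecke operators. The flow gives an equivariant homotopy from the identity to $\mathsf t_u$.

The isometry $\gamma\mathsf t_u$ has translation length at least that of $\gamma$. So the distance from $\mathsf t_uz$ to $\gamma^{-1}z$ is bounded only for $z$ near the axis, uniformly in $u$. The traces involving this homotopy are therefore finite sums, and $\Tr_\gamma(Z)=\Tr_\gamma(\mathsf t_uZ)$ for our two operators $Z$. For large $u$ this distance is large for every $z$. Hence both traces vanish.

\emph{Step 4: elliptic classes.} In the remaining case $F(\gamma)=F(\sqrt{-\Delta})$ is a CM field, and $\Gamma_\gamma=F(\gamma)^\times$. Embed it in $F_p$ by its action on $e_\gamma$. An element $z\in\Gamma_\gamma$ then adds $\ell_v(z)$ to $s_v$. Let $n_v(\sy)$ be the valuation at $v$ of the second diagonal entry of $\sx_0^{-1}\sy_p$. Then $z$ adds $\ord_v(z)$ to $n_v$, and $[\DD,n_v]=-\zeta_vU_v$.

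The stabilizer in $\Gamma_\gamma$ of the prime-to-$p$ component $\sy^p$ consists of $p$-units of relative norm $1$. The homomorphism $\ell_v-\sum_{v'}\Ll_{vv'}(\eta)\ord_{v'}$ vanishes on these. So there is a function $s'_v$ of $\sy^p$ alone which transforms by this homomorphism. It commutes with $\DD$. The difference
\[
s''_v=s_v-s'_v-\sum_{v'}\Ll_{vv'}(\eta)\,n_{v'}
\]
is $\Gamma_\gamma$-invariant, and
\[
\theta_v=\sum_{v'}\Ll_{vv'}(\eta)(-\zeta_{v'}U_{v'})+[\DD,s''_v].
\]
The commutators contribute nothing to $\Tr_\gamma$. Since the $\zeta_v$ anticommute, the term of $\gamma$ in $L^\sharp(\tau)$ is $\Ll(\eta)$ times its term in $L(\tau)$. An elliptic element has one fixed point in $X$, of index $1$. So the latter term is $\kappa(\alpha)\N(1-\beta/\alpha)^{-1}\sum_{\sx\in\Gamma_\gamma\backslash\calY}\Phi_\tau(\sx^{-1}\gamma\sx)$. With Lemma \ref{mass}, this proves (\ref{geom}).

\emph{Step 5: the spectral side.} We treat i) and ii) together, with $T_1=T(w)$ and $h'=h$ in case ii). The operator $\widetilde U=\mathsf rU\mathsf i$ is compact and commutes with the differential. If $Z$ commutes with $\DD$, then $\Tr(U^nZ)$ is the supertrace of $\widetilde U^n\mathsf rZ\mathsf i$. Riesz theory splits $\calC_0[\zeta]$ into two subcomplexes. The first has finite rank and carries the eigenvalues of $\widetilde U$ of norm at least $\|P\|^{h'}$. The second contributes $o(\|P\|^{h'n})$ to our traces.

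On the quotient of $\mathcal A_\sx$ by the polynomials of degree at most $w-2$, the operator $U$ has norm at most $\|P\|^{\min w_\sigma-1}$. So modulo the $\zeta_v$, the first subcomplex computes classical homology. This homology $\calM$ lies in the middle degree, as $w$ is large. By the Jacquet--Langlands correspondence and Section \ref{Hecke}, it is a sum of parts attached to admissible $y$ of slope at most $h'$. These have $\nu_{y,v}\neq1$, since the slope is small. On the part of $y$, the operator $T_\tau$ is $e_y(\tau)$ times a fixed operator at $S'$, and $U_v$ is the scalar
\begin{equation}\label{Uv}
\nu_{y,v}(\varpi_v)\,|\varpi_v|^{-1}\,\varpi_v^{w-2}\,\kappa(\varpi_v)^{-1}.
\end{equation}

By the perturbation lemma, the first subcomplex is homotopy equivalent to $\calM[\zeta]$. As $\calM$ lies in one degree, the differential there is $\sum_v\zeta_vU_v$, and the Hecke operators act in the natural way. All this holds over a small neighbourhood of $\kappa$, over which $\calM$ deforms to a free module. So $\theta_v$, which is the derivative of the differential, becomes $\sum_{v'}\zeta_{v'}\partial_vU_{v'}$ up to homotopy.

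In case i), $T_1$ acts by zero on $\calM$, and both traces on $\calM[\zeta]$ vanish. In case ii), only the summand belonging to the family $x_w$ contributes. On it, $U_{v'}$ is the scalar (\ref{Uv}) at a dense set of weights, hence at all nearby weights. By (\ref{Jacobian}), $\partial_vU_{v'}=-\Ll_{vv'}(w)U_{v'}$. So $\prod_v\theta_v=\Ll(w)\prod_v(-\zeta_vU_v)$ on this summand. Together with (\ref{geom}), this proves the proposition.
\end{proof}

\section{A formula for the $g$-th derivative}\label{proofMT}

We now prove Theorem \ref{MainTh} ii). It is the case $w=k$ of the following statement about the whole family.

\begin{theo}\label{Family}
For all $w\in\Omega$ we have $L_p(w,\langle\cdot\rangle^s)=\Ll(w)\,s^g+O(s^{g+1})$.
\end{theo}

\begin{proof}[Proof when $F\neq\Q$]
By Theorem \ref{GS} and (\ref{defJ}),
\[
J(\tau;w,\langle\cdot\rangle^s)=G^\sharp(\tau,w)\,s^g+O(s^{g+1}),\qquad G^\sharp(\tau,w)=\sum_t\Ll(\eta)\,\kappa_w(t)H(t,\tau,1).
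\]
The limit (\ref{limit}) is uniform near $s=0$, so it commutes with taking Taylor coefficients. Hence $L_p(w,\langle\cdot\rangle^s)$ vanishes to order at least $g$. The coefficient of $s^g$ is the analytic function $c^{-1}\lim\mathsf a^{-n}G^\sharp(TU^n,w)$. It suffices to identify it for $w\in\calK$. For such $w$, Proposition \ref{Zagier} with $\xi=1$ gives $\lim\mathsf a^{-n}G(TU^n;w,1)=c$. Since $\|\mathsf a\|=\|P\|^h$, we have to prove
\begin{equation}\label{last}
G^\sharp(TU^n,w)=\Ll(w)\,G(TU^n;w,1)+o(\|P\|^{hn}).
\end{equation}

Write $\prod_\sigma(1+Y_\sigma)^{w_\sigma-2}(1-Y_\sigma)=\sum_{i\geq0}b_iY^i$. This is a finite sum, with $b_0=1$. We have $t=\alpha(1+\beta/\alpha)$ and $\beta/\alpha=m/\alpha^2$. So, for small $m$,
\[
\kappa_w(t)=\sum_ib_i\,m^i\,\frac{\kappa_w(\alpha)\alpha^{-2i}}{\N(1-\beta/\alpha)}.
\]
Let $T_i$ be obtained from $T(w)$ by replacing each $\tau$ with $m^i\tau$. Then
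\[
G(TU^n;w,1)=\sum_ib_iP^{n|i|}A(T_iU^n,w-2i),
\]
and the same identity holds for $G^\sharp$ and $A^\sharp$.

The numbers $H(t,\tau,1)$ are bounded, by Lemma \ref{mass}. So are the numbers $\Ll(\eta)H(t,\tau,1)$, which up to units are Taylor coefficients of the terms of (\ref{defJ}). Hence the terms with $|i|>h$ are $o(\|P\|^{hn})$. The same holds for $0<|i|\leq h$, by Lemma \ref{isolate} and Proposition \ref{Lefschetz} i) with $h'=h-|i|$. Proposition \ref{Lefschetz} ii) compares the terms with $i=0$, and gives (\ref{last}).
\end{proof}

\begin{proof}[Proof when $F=\Q$]
Again it suffices to treat $w\in\calK$. Let $F_1$ be the layer of degree $p$ in the cyclotomic $\Z_p$-extension, and take $S$ large enough for $F_1$. Let $x'$ be the base change of $x_w$ to $F_1$. The number $\nu_{x_w}(p)$ has valuation $2h+1-w\neq0$. So $x'$ satisfies (H1). For the same reason $x_w$ has no CM by a field ramified at $p$, so $x'$ satisfies (H3). It satisfies (H2) because its slope is small.

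By Proposition \ref{etale}, the base changes of the neighbours $x_{w'}$ of $x_w$ are the members of parallel weight of the family through $x'$. Let $\eps$ run over the characters of $\mathrm{Gal}(F_1/\Q)$. For $\eps\neq1$ we have $L_p(w,\eps)\neq0$, by the interpolation formula and the non-vanishing of $L(1,\Ad\pi_{x_w}\otimes\eps^{-1})$. Inductivity of $L$-factors and $\gamma$-factors gives
\[
L_p^{F_1}(w',\xi)=L_p(w',\xi)\prod_{\eps\neq1}\frac{L_p(w',\xi\eps)}{L_p(w',\eps)}
\]
at a dense set of points, hence for all $w'$ near $w$ and all $\xi$. So both $p$-adic $L$-functions have the same derivative at $\xi=1$. As $p$ is totally ramified in $F_1$, formula (\ref{Jacobian}) gives $\Ll(x')=\Ll(w)$. The theorem for $F_1$ now gives the theorem for $\Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CoroEll}]
Condition (H3) holds by \cite{NT}. At a multiplicative prime, $\nu_v=|\cdot|$ and the refinement is ordinary, so (H1) and (H2) hold. At a good prime, (H1) is the hypothesis $a_v(A)^2\neq4\,\N v$. If (H2) failed there, the Frobenius endomorphism of the reduction would preserve the Hodge line of $H^1_{\mathrm{dR}}(A/F_v)$. A multiple of it would then lift to an endomorphism of $A$ over $F_v$ \cite[Theorem 3.15]{BO}. This endomorphism is not an integer, so $A$ would have CM.
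\end{proof}

\end{document}
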